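# The main conjecture for semi-ordinary Rankin–Selberg products, via Eisenstein congruences on quaternionic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $p$-ordinary newform and $g$ a newform of smaller weight and arbitrary slope at $p$. We prove a lower bound for the Selmer groups of $f\otimes g$, opposite to the bound given by Beilinson–Flach elements. Together, the two bounds prove the cyclotomic Iwasawa main conjecture for $f\otimes g$ up to powers of $p$. This includes twists of $f$ by Hecke characters of an imaginary quadratic field in which $p$ is inert. The proof uses Eisenstein congruences on an inner form of $\mathrm{SO}_8$, and also applies to Hilbert modular forms.

## 1. Introduction

Fix a prime $p\ge5$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Let $f,g$ be cuspidal newforms of weights $k_f>k_g\ge1$ and levels $N_f,N_g$, with $N_f,N_g,p$ pairwise coprime. Assume that $f$ is ordinary at $p$ and has no CM. The nebentypes and the slope of $g$ are arbitrary. The motivating example is the theta series $g=\theta(\psi)$ of a Hecke character of an imaginary quadratic field in which $p$ is inert. Our goal is to show that the zeros of the $p$-adic $L$-function of $f\otimes g$ come from the Selmer group, with their multiplicities.

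### 1.1. Previous works

**Upper bounds.** Under big image hypotheses, the characteristic ideal divides the $p$-adic $L$-function. This is due to Kings–Loeffler–Zerbes [KLZ, §11] for ordinary $g$. For non-ordinary $g$ it is due, up to powers of $p$, to Büyükboduk–Lei [BL, Theorem 5.1.2], whose work is our starting point.

**Lower bounds.** Skinner–Urban [SU] and Wan [Wa] treat twists of a modular form by Hecke characters of an imaginary quadratic field. Their Eisenstein series live on unitary groups, and $p$ must split. Jha–Shekhar–Vangala [JSV] study forms $g$ congruent to an Eisenstein series. For two general forms, the closest work uses congruences with Yoshida lifts [AK, BDS, HP]. That method sees the near-central value of pairs with matching central characters, but not the cyclotomic variable.

### 1.2. The strategy

The outline is that of [SU]. The choice of group and Step 2 are the main new points.

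**Step 1.** Over a totally real field of even degree, $f\otimes g$ gives a holomorphic cusp form on an inner form of $\mathrm{SO}_4$. We induce it to an inner form of $\mathrm{SO}_8$, using Garrett's pullback method and the twisting device of [BS]. The constant term is the product of our $p$-adic $L$-function and an abelian one.

**Step 2.** The other Fourier coefficients are Rankin–Selberg integrals against quaternionic theta series. These series span essentially all cusp forms of their weight. An argument with the Cartier operator then gives a nonzero coefficient at any prescribed $p$-adic point.

**Step 3.** A variant of the lattice constructions of [Ur, BC1] turns congruences into Selmer classes. Wiles' theorem accounts exactly for the abelian factor.

**Step 4.** We reach small weights by $p$-adic approximation. As in [BCS], the upper bound then separates the two factors of a quadratic base change.

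### 1.3. The setting

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, which we enlarge when needed, and $\varpi$ a uniformizer. Let $\kappa$ be the cyclotomic character, of Hodge–Tate weight $1$, and $\omega$ its Teichmüller part. We use geometric Frobenius, so that $\kappa$ corresponds to $|\cdot|$.

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension, $\Lambda=\mathcal O[[\Gamma]]$, and $\boldsymbol\chi$ the tautological character. For a character $\chi_0$ of $\Gamma$, write $\operatorname{ord}_{\chi_0}$ for the order of a function, or the length of a localized module, at $\chi_0$. Let $\mathfrak X$ be the set of finite order characters of $\Gamma$ of sufficiently large conductor. For functions on $\mathfrak X$, write $a\doteq b$ if $a(\chi)=c\,\chi(\gamma)b(\chi)$ for fixed $c\neq0$ and $\gamma\in\Gamma$.

**Definition 1.1.** Let $F$ be totally real with $p$ inert. Let $W$ be a representation of $G_F$ with a $G_{F_p}$-stable subspace $W^+$. Let $\Sigma$ be a finite set of finite places prime to $p$, and $S=\Sigma\cup\{p\}$.

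i) Put $L^*_\Sigma(W)=\gamma(W^+)^{-1}L^S(W,0)$ and $L^*=L^*_\emptyset$. Here $\gamma$ is the local gamma factor at $p$ and $s=0$.

ii) Suppose $W$ is unramified outside $S$. Let $T\subset W^*(1)$ be a lattice and $\mathbf A=T\otimes\Lambda^\vee(\boldsymbol\chi^{-1})$. Let $\mathbf A^+$ be the submodule given by the annihilator of $W^+$. Define $X_\Sigma(W)$ as the Pontryagin dual of
$$\ker\big(H^1(G_{F,S},\mathbf A)\to H^1(F_p,\mathbf A/\mathbf A^+)\big).$$
Define $X(W)$ by also requiring local triviality at $\Sigma$.

By [GV, Proposition 2.4],
$$\operatorname{ord}_{\chi_0}X_\Sigma(W)\le \operatorname{ord}_{\chi_0}X(W)+\sum_{v\in\Sigma}\operatorname{ord}_{\chi_0}L_v(W\boldsymbol\chi,0)^{-1}.\tag{1.1}$$

Now take $W=\rho_f\otimes\rho_g\otimes\omega^i$ for any $i$, and $W^+=\rho_f^+\otimes\rho_g\otimes\omega^i$, where $\rho_f^+$ is the unramified line. Hida's function $L_p(W)\in\Lambda[1/p]$ satisfies
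$$L_p(W)(\chi\kappa^j\omega^{-j})\doteq L^*(W\chi\kappa^j\omega^{-j})\qquad(k_g\le j<k_f).\tag{1.2}$$
It varies continuously in Hida families, and (1.2) holds for their classical members [Hi1, Lo]. It is nonzero if $k_f\ge k_g+2$, since then the values at $j=k_f-1$ do not vanish.

### 1.4. Conjecture and results

**Conjecture 1.2** (Greenberg; see [BL, §4.2]). *The module $X(W)$ is torsion, and $L_p(W)$ generates $\operatorname{char}X(W)$ in $\Lambda[1/p]$.*

Consider the hypothesis

**(Res)** $\bar\rho_f\otimes\bar\rho_g$ is absolutely irreducible, $f$ is $p$-distinguished, and so is $g$ if $k_g=1$.

Let $F$ be a real quadratic field in which all primes dividing $pN_fN_g$ are inert. Write $W'$ for the twist of $W$ by its quadratic character.

**Theorem A.** *Assume* (Res). *If $k_f=k_g+1$, assume also that $L_p(W)L_p(W')\ne0$. Then*
$$L_p(W)L_p(W')\ \text{ divides }\ \operatorname{char}X(W)\cdot\operatorname{char}X(W')\quad\text{in }\Lambda[1/p].$$

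**Theorem B.** *Suppose in addition that the upper bound of* [KLZ] *or* [BL] *applies to $W$ and $W'$. Then Conjecture 1.2 holds for $W$.*

**Corollary C** (inert primes). *Let $p\ge7$ be inert in an imaginary quadratic field $K$. Let $g=\theta(\psi)$ have weight $k_g\geq 2$, where $\psi$ has conductor prime to the discriminant of $K$. Assume that*

- *$k_f\ge k_g+2$, $k_g\ne p+1$ and $p+1\nmid k_g-1$;*
- *$f$ is $p$-distinguished and $\bar\rho_f(G_{\mathbb Q(\mu_{p^\infty})})\supset\mathrm{SL}_2(\mathbb F_p)$.*

*Then Conjecture 1.2 holds for $f_{/K}\otimes\psi$, for every $i$.*

**Corollary D.** *In Theorem B, suppose that $k_f-k_g$ is odd and $i=j:=(k_f+k_g-1)/2$. Then $L(f\otimes g,j)=0$ if and only if $H^1_{\rm f}(\mathbb Q,(\rho_f\otimes\rho_g)^*(1-j))\neq0$.*

No self-duality or root number condition is needed. These results rest on a lower bound for Hilbert modular forms, Theorem 2.1, which uses no Euler system.

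We do not determine $\mu$-invariants. Corollary C proves [BL, Conjecture 1.4.1] at the indicated classical weights, but we do not prove the several-variable conjectures of [BL]. We use [Shin], whose hypothesis, the twisted weighted fundamental lemma, is proved in the preprint [HD].

### 1.5. Layout

Section 2 introduces quaternionic modular forms. Sections 3–6 carry out Steps 1–4. The appendix proves the spanning criterion used in Steps 2 and 3.

## 2. Quaternionic modular forms

### 2.1. The lower bound for Hilbert modular forms

Until the end of §5, $F$ is totally real of even degree and $p$ is inert in $F$. Let $\mathcal O_p\subset F_p$ be the valuation ring and $q$ its residue cardinality. Characters of $\mathcal O_p^\times$ are extended to $F_p^\times$ by $p\mapsto1$.

Fix integers $h\ge10$ and $w\ge0$. Let $\pi_1,\pi_2$ be unitary cuspidal representations of $\mathrm{GL}_2(\mathbb A_F)$ with the same central character, holomorphic of parallel weights $2h+w$ and $w+2$. Normalize their Galois representations $\rho_1,\rho_2$ to have largest Hodge–Tate weight $0$. Assume that $\pi_1$ has no CM, that $\rho_1|_{G_{F_p}}$ has a stable line $\rho_1^+$ of weight $0$, and that $\pi_2$ is unramified at $p$. Put
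$$\sigma=\rho_1\otimes\rho_2^\vee\otimes\kappa^{h-1},\qquad\sigma^+=\rho_1^+\otimes\rho_2^\vee\otimes\kappa^{h-1}.$$
Then $\sigma$ is orthogonal and absolutely irreducible, and $\sigma^+$ is isotropic. Let $\eta$ be the finite order character of $\mathcal O_p^\times$ given by $\rho_1^+$. Define a unit $\alpha$ by $\det\sigma^+=\kappa^{2h+w-1}\eta^2\,\mathrm{ur}(\alpha)$.

Fix a finite order Hecke character $\xi_0$, and assume:

**(Gen)** Some $\tau_0\in G_{F_p}$ with $\kappa(\tau_0)=\xi_0(\tau_0)=1$ has eigenvalues $x_1,x_2$ on $\sigma^+$ such that $x_ix_j\neq\pm1$ for all $i,j$.

For a character $\chi$ of $\Gamma$, write
$$\xi=\xi_0\chi\kappa^h,\qquad \nu=\xi^2,\qquad\mathsf b=\xi\kappa^{-2},\qquad\mathsf a=\xi\kappa^{-3}.$$
For $\chi\in\mathfrak X$ we also regard these as Hecke characters. Put $W=\sigma\otimes\xi_0\kappa^{h-1}$, with $W^+$ given by $\sigma^+$. Let $\Sigma\neq\emptyset$ contain the places away from $p$ where $F$, $\pi_i$ or $\xi_0$ ramify, and the finite set, depending only on $F$, excluded in [Shin].

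**Theorem 2.1.** *Let $\mathcal L\in\Lambda[1/p]$ satisfy $\mathcal L(\chi)\doteq L^*_\Sigma(W\chi)$. Let $\chi_0$ be a character of $\Gamma$ at which the weight of $\mathsf b$ is not $0$, $\frac12$ or $1$. Then*
$$\operatorname{ord}_{\chi_0}\mathcal L\le\operatorname{ord}_{\chi_0}X_\Sigma(W).$$

Here the weight of a character is the $s\in\overline{\mathbb Q}_p$ for which it equals $\kappa^s$ on an open subgroup. Such functions $\mathcal L$ are constructed in [Hi2]. We fix $\chi_0$ as in the theorem.

### 2.2. Groups and forms

Let $D/F$ be the totally definite quaternion algebra split at all finite places, with involution $*$ and reduced norm $\mathrm N$. Fix a maximal order and compatible identifications $D_v=M_2(F_v)$. Let $\mathcal H_n\subset M_n(D)$ be the Hermitian matrices, with pairing $\frac12\mathrm{Trd}(TX)$. At finite places they are identified with alternating matrices of size $2n$. The Pfaffian satisfies $\mathrm{Pf}^2=\mathrm N$ and $\mathrm{Pf}(1)=1$.

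Let $G_n$ be the identity component of $\{g\in\mathrm{GL}_{2n}(D):gJg^*=J\}$, where $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. It is an inner form of $\mathrm{SO}_{4n}$, split at finite places. Its Siegel parabolic $P_n$ consists of the products of $m(a)=\mathrm{diag}(a,a^{*-1})$ and $n(X)=\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$. Write $\bar n(X)$ for the opposite unipotent elements.

The group $G_1$ is the image of $\{(g,d)\in\mathrm{GL}_2\times D^\times:\det g\cdot\mathrm Nd=1\}$. Let $\pi$ be the tensor product of $\pi_1$ and the transfer of $\pi_2$ to $D^\times$. Restriction embeds $\pi$ in the cusp forms on $G_1$, because $\pi_1$ has no self-twist. Its Satake parameters are those of $\sigma$. The normalized Jacquet module of $\pi_p$ along $P_1$ is $\pi^+\oplus(\pi^+)^\vee$, where $\pi^+$ is the representation of $\mathrm{GL}_2(F_p)$ attached to $\sigma^+$.

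A *form of weight $(h,w)$* on $G_n$ is a holomorphic automorphic form with automorphy factor $\varrho=\bigotimes_{v\mid\infty}\mathrm N^h\otimes\mathrm{Sym}^w$. Let $V_n$ be the space of $\varrho$. The splitting of $D_p$ gives it an $\mathcal O$-lattice. The Fourier coefficients $c(T,g)\in V_n$, for $g\in G_n(\mathbb A_f)$, satisfy
$$c(T,m(\gamma)g)=\varrho(\gamma^*)^{-1}c(\gamma^*T\gamma,g)\qquad(\gamma\in\mathrm{GL}_n(D)).\tag{2.1}$$

Call $c(T,m(a))$ *standard* if $a_p\in\mathrm{GL}_{2n}(\mathcal O_p)$. By strong approximation the standard coefficients determine the form. Those of a given form are bounded and lie in a finite extension of $\mathbb Q_p$. This is the rationality and boundedness of Fourier expansions on Shimura varieties of Hodge type [Ha, MP]. All forms below are spherical outside $S$.

A *family* is a collection of forms indexed by $\mathfrak X$, of fixed weight and tame level, whose standard coefficients, after multiplication by a single constant, are interpolated by elements of $\Lambda$.

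### 2.3. Hecke operators and boundary values

A form on $G_2$ has *type* $(\eta,\xi)$ if it is fixed by $n(\mathcal H_2(\mathcal O_p))$, and $m\left(\begin{smallmatrix}a_1&*\\0&a_2\end{smallmatrix}\right)\in m(\mathrm{GL}_4(\mathcal O_p))$ acts by $\eta(\mathrm Na_1)\xi(\mathrm Na_2)$. These elements form the integral points of a parabolic $\mathcal P$ with Levi $\mathrm{GL}_2\times\mathrm{GL}_2$. Let $K_p(r)$ be the preimage of $\mathcal P(\mathcal O_p/p^r)$. Type $\eta$ on $G_1$ is defined in the same way.

For an integral matrix $a$ at $p$, put $[a]=\int_{\mathcal H_n(\mathcal O_p)}n(X)m(a)\,dX$. On $G_1$ let $U=q^{2h+w}[p]$. On $G_2$ let
$$U_1=q^{2h+w}\sum_{u\in M_2(\mathcal O_p/p)}\left[\begin{smallmatrix}p&u\\0&1\end{smallmatrix}\right],\qquad U_2=q^{3h+w}\sum\left[\begin{smallmatrix}p&u\\0&a_2\end{smallmatrix}\right],\qquad U_3=q^{4h+w}[p].$$
The second sum runs over the $q^2(q+1)$ cosets in the double coset of $\mathrm{diag}(p,p,p,1)$, with $\det a_2=p$.

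By (2.1) and weak approximation, these operators preserve integrality of standard coefficients, as do the spherical Hecke operators outside $S$. Each $[a]$ takes families to families. Let $e_{\rm ord}$ be the ordinary projector for $U$, respectively $U_1U_3$.

By Casselman's canonical lifting, the vectors of type $(\eta,\xi)$ and finite slope for $U_1U_3$ are identified with the vectors of that type in the Jacquet module along $\mathcal P$. On a constituent with normalized inducing characters $\mu_1,\dots,\mu_4$, all evaluated at $p$,
$$U_1=q^{2h+w-1}\mu_1\mu_2,\qquad U_2=q^{h-2}(\mu_3+\mu_4)U_1,\qquad U_3=q^{2h-5}\mu_3\mu_4U_1.\tag{2.2}$$

Let $Q\subset G_2$ be the parabolic stabilizing the last basis row vector up to $D^\times$. Its Levi is $G_1\times D^\times$. A form $\mathcal G$ is cuspidal exactly when its constant term $\partial\mathcal G$ along $Q$ vanishes. Let $I(\xi)$ be the space of smooth functions $s$ from $G_2(\mathbb A_f)$ to cusp forms of weight $(h,w)$ on $G_1$ such that
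$$s\big(u\,m(\mathrm{diag}(1,d))\,g_1g\big)=\xi(\mathrm Nd)\,g_1s(g)$$
for $u$ in the unipotent radical. For $h\ge6$, the Klingen Eisenstein series of $s$ converges and has constant term $s$.

Call $s$ *good* if, for $g\in G_2(\mathbb A_f^p)$ and $a\in\mathrm{GL}_2(D_p)$, the condition $s(g\,m(a))\ne0$ forces $a_{11}$ to be invertible and $a_{11}^{-1}a_{12}$ integral. Sections supported on $Q(F_p)K_p(r)$ at $p$, with $r\ge1$, are good.

**Lemma 2.2.** *Let $s\in I(\xi)$ have type $(\eta,\xi)$, and let $g\in G_2(\mathbb A_f^p)$.*

i) *If $s$ is good, so are $U_1s$ and $U_3s$. Their values at $g$ are $Us(g)$ and $\xi_0(p)^2Us(g)$. Hence $(e_{\rm ord}s)(g)=e_{\rm ord}(s(g))$.*

ii) *If $s$ has finite slope, it is good, it is determined by its restriction to $G_2(\mathbb A_f^p)$, and $U_2s=\xi_0(p)(1+q)U_1s$.*

*Proof.* i) The terms of $U_1$ replace $(a_{11},a_{12})$ by $(pa_{11},a_{11}u+a_{12})$. So goodness is preserved, and only $u=0$ contributes at $a=1$. For $U_3$, note that $m(p)\in Q$.

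ii) At fixed tame level, $I(\xi)$ is induced at $p$ from $\mathcal V\otimes\xi$ for an admissible representation $\mathcal V$ of $G_1(F_p)$. On $\mathcal O_p^\times$ we have $\xi\ne\xi^{-1},\eta^{\pm1}$. So only one term of the geometric lemma contains the type $(\eta,\xi)$: the Jacquet module of $\mathcal V$ tensored with $\xi$. By (2.2) this gives the formula for $U_2$. It also shows that the finite slope spaces in $I(\xi)$ and $\mathcal V$ have the same dimension.

A finite slope vector of $\mathcal V$ is the value at $1$ of a section supported on $Q(F_p)K_p(r)$. By i), the finite slope part of that section is good and has the same value. So evaluation at $1$ is surjective, hence bijective. ∎

### 2.4. Galois representations

**Proposition 2.3.** *Let $\Pi$ be a cuspidal representation of $G_2$ containing a form of weight $(h,w)$ and type $(\eta,\xi)$ on which $U_1,U_2,U_3$ act by units. Then the corresponding generalized eigenspace in $\Pi_p$ is a line. There is a semisimple orthogonal representation $\rho_\Pi$ of $G_{F,S}$ of dimension $8$, matching the Satake parameters of $\Pi$, such that:*

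i) *$\rho_\Pi$ has no one-dimensional constituent;*

ii) *$\rho_\Pi|_{G_{F_p}}$ has stable subspaces $Y_2\subset Y_3\subset Y_4$, with $\dim Y_i=i$, and the same semisimplification as $Y_4\oplus Y_4^\vee$. Moreover*
$$\det Y_2=\kappa^{2h+w-1}\eta^2\mathrm{ur}(U_1),\quad Y_3/Y_2=\kappa^{h-2}\xi^\circ\mathrm{ur}(z),\quad Y_4/Y_3=\kappa^{h-3}\xi^\circ\mathrm{ur}\big(U_3/(U_1z)\big).$$
*Here $\xi^\circ=\xi_0\chi|_{\mathcal O_p^\times}$, and $z$ is the unit root of $X^2-(U_2/U_1)X+qU_3/U_1$.*

*Proof.* The representation $\Pi_p$ is a subquotient of a principal series with $(\mu_i)|_{\mathcal O_p^\times}=(\eta,\eta,\xi,\xi)$. Its Jacquet module has at most two independent vectors of this type. They correspond to $(\mu_1,\mu_2)$ and $(\mu_1^{-1},\mu_2^{-1})$, and by (2.2) only one is ordinary. This proves the first claim.

By [Shin], $\Pi$ has a weak transfer $\Pi'$ to $\mathrm{GL}_8$. It is a self-dual isobaric sum of unitary discrete representations, with the same Satake parameters and infinitesimal character
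$$\{\pm(h+w),\ \pm(h-1),\ \pm(h-2),\ \pm(h-3)\}.$$
This is regular, so each summand is self-dual. Hence $\rho_\Pi$ exists and is de Rham with these weights. It is compatible with $\Pi'_p$ up to semisimplification [BLGGT], and orthogonal [BC2].

A one-dimensional constituent would be a finite order twist of $\kappa^j$ with $|j|\ge h-3$. But the Satake parameters of $\Pi'$ have absolute value between $q_v^{-4}$ and $q_v^4$. This proves i).

For a finite order Hecke character $\zeta$, compare the functional equation of $L(s,\Pi'\otimes\zeta)$ with that of the doubling $L$-function of $\Pi\otimes\zeta$ [LR, Ka]. The products of their gamma factors over the bad places agree. The divisors of the factors at $p$ have period $2\pi i/\log p$. Every other factor has only finitely many zeros and poles on a progression with this period. So the factors at $p$ have the same divisor.

The doubling factor at $p$ is $\prod\gamma(s,\mu_i^{\pm1}\zeta)$. The divisor of a gamma factor determines the unramified characters in a semisimple Weil representation. Varying $\zeta$, we see that $\Pi_p'$ has cuspidal support $\{\mu_i^{\pm1}\}$. By (2.2), the Newton and Hodge polygons of $\rho_\Pi$ meet at the abscissae $2,3,4$. Weak admissibility gives the $Y_i$ and the stated characters. Self-duality gives the remaining constituents. ∎

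## 3. Eisenstein series and $p$-adic $L$-functions

### 3.1. Siegel Eisenstein series

Let $I_n(\xi)$ be the space of smooth functions on $G_n$ with $\mathsf f(m(a)n(X)g)=\xi(\mathrm Na)\mathsf f(g)$. For a local section, let $\mathcal W_B(\mathsf f)$ be the Fourier transform of $X\mapsto\mathsf f(Jn(X))$ at a nondegenerate $B$. These values determine $\mathsf f$, and
$$\mathcal W_B(m(a)\mathsf f)=(\xi^{-1}|\cdot|^{2n-1})(\mathrm Na)\,\mathcal W_{a^*Ba}(\mathsf f).\tag{3.1}$$

For a Schwartz function $\Phi$, let $\mathsf f_\Phi$ be supported on the big cell with $\mathsf f_\Phi(Jn(X))=\Phi(X)$. Thus $\mathcal W_B(\mathsf f_\Phi)=\widehat\Phi(B)$. If $\nu_p$ has conductor $p^r$, let $\mathsf f^0$ be the section at $p$ supported on $P_n\bar n(p^r\mathcal H_n(\mathcal O_p))$ and equal to $1$ on the second factor.

**Lemma 3.1.** i) *For the spherical section at $v\notin S$, we have $\mathcal W_B=b_n(B,z)$, where $z$ is the value of $\nu$ on a uniformizer. This polynomial vanishes unless $B$ is integral, and it is divisible in $\mathbb Z[z]$ by $\prod_{i=0}^{n-1}(1-q_v^{2i}z)$. Also*
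$$b_1(t,z)=(1-z)\sum_{j=0}^{v(t)}(q_vz)^j,\qquad b_{n+1}(B\oplus1,z)=(1-z)\,b_n(B,q_v^2z).$$

ii) *Let $\mathbf 1$ be the indicator function of $\mathcal H_n(\mathcal O_p)$. Then $\mathsf f^0$ is the image of $\mathsf f_{\mathbf 1}\in I_n(\xi^{-1}|\cdot|^{2n-1})$ under the standard intertwining operator, and*
$$\mathcal W_B(\mathsf f^0)=\prod_{i=0}^{n-1}\gamma(\nu\kappa^{-2i})\cdot(\nu|\cdot|^{1-2n})(\mathrm{Pf}B)\,\mathbf 1(B).$$

*Proof.* i) The $b_n$ are the Siegel series of [Sh]. At $z=q_v^{-2j}$, $b_n(B,z)$ is the density of representations of $B$ by the unimodular alternating form of rank $2j$. A hyperbolic plane is represented with density $1-q_v^{-2j}$, and its complement is unimodular of rank $2j-2$. This gives the recursion.

ii) On the big cell, the image of $\mathsf f_{\mathbf 1}$ is the convolution of $\nu^{-1}\circ\mathrm{Pf}$ with $\mathbf 1$, in the sense of analytic continuation. We may evaluate at $X=\mathrm{diag}(x_i)$.

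If all $|x_i|\ge q^r$, the integrand is constant. Otherwise, some $x_i$ can be multiplied by a unit $u$ with $\nu(u)\ne1$ without changing $X+\mathcal H_n(\mathcal O_p)$. This is induced by an element of $\mathrm{GL}_{2n}(\mathcal O_p)$ that multiplies Pfaffians by $u$, so the integral vanishes. These are the values of $\mathsf f^0$. The formula follows from Igusa's evaluation of the Fourier transform of $\nu^{-1}\circ\mathrm{Pf}$ [Ig]. ∎

Suppose $h>2n-1$. Let $\mathbf E_n(\xi,\Phi)$ be the Eisenstein series of weight $(h,0)$ formed with $\mathsf f_\Phi$ at $\Sigma$ and $\mathsf f^0$ at $p$, multiplied by $\prod_{i=0}^{n-1}L_\Sigma^*(\nu\kappa^{-2i})$. For these characters we take $W^+=W$ in Definition 1.1.

Only positive definite $B$ occur among its standard coefficients, because $\mathsf f_\Phi$ is supported on the big cell. The archimedean factor is a constant times $\mathrm{Nm}_{F/\mathbb Q}(\mathrm{Pf}B)^{2h-2n+1}$. Its $p$-part cancels that in Lemma 3.1 ii). So $\mathbf E_n(\xi,\Phi)$ is a family.

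For $g\in G_2(F_\Sigma)$, the usual constant term formula gives
$$\partial\mathbf E_2(g)=L^*_\Sigma(\nu\kappa^{-2})\,\mathbf E_1,\tag{3.2}$$
where $\mathbf E_1$ is formed with the section $g_1\mapsto\mathsf f_\Phi(g_1g)$. By [DR] and the functional equation, each $L^*_\Sigma(\nu\kappa^{-2i})$ is interpolated by a nonzero element of $\operatorname{Frac}\Lambda$. Write $\mathcal Z$ for the one with $i=2$.

Let $\beta=\eta\xi^{-1}$ on $\mathcal O_p^\times$, extended by zero. Let $\mathbf E_n^\flat$ be obtained by multiplying $c(T,m(a))$ by $\beta((a_p^*Ta_p)_{11})$. Each member is a combination of unipotent translates of $\mathbf E_n$. It is a family of type $\eta$ for $n=1$, and of type $(\eta,\xi)$ for $n=2$.

### 3.2. The pullback

Let $\mathrm{Sp}=\{u\in\mathrm{GL}_2(D):uu^*=1\}$. The dual pair $G_1\times\mathrm{Sp}$ has a Weil representation $\Omega$ on Schwartz functions of row vectors $x\in D^2$. For $\mathbf v\in V_2$, the theta series $\theta(\varphi,\mathbf v)$ has weight $(2,w)$ and coefficients
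$$c(t,m(d))=|\mathrm Nd|^2\sum_{xx^*=t}\varphi(d^*x)\,\mathrm{Sym}^w(x)\mathbf v.$$
Call it *standard* if, outside $S$, $\varphi$ is the indicator function $\mathbf 1_u$ of $\{x:xu\text{ integral}\}$ for some $u\in\mathrm{Sp}(\mathbb A_f^S)$. Call $\varphi_\Sigma$ *cuspidal* if all its translates under $\mathrm{SL}_2(F_\Sigma)$ vanish wherever $x_vx_v^*=0$ for some $v\in\Sigma$.

Write $B\in\mathcal H_3$ as $\left(\begin{smallmatrix}t&x\\x^*&T\end{smallmatrix}\right)$. Let $\mathcal D$ be the differential operator that multiplies the $B$-th Fourier coefficient by $\mathrm{Sym}^w(x)$, followed by restriction to $G_1\times G_2$. It takes weight $(h,0)$ to weight $(h,w)$ in each variable. Indeed, $\mathrm{Sym}^{w-1}(\wedge^2\mathbb C^6)$ contains $\mathrm{Sym}^w$ of neither $\mathrm{GL}_2$ nor $\mathrm{GL}_4$, so the lowering operators kill the result.

Let $\lambda_p$ be the functional on $\pi_p$ that projects to $\pi^+$ in the Jacquet module, and then to its line of type $\eta$. Choose $0\ne\mathcal A_\Sigma\in\pi_\Sigma^\vee$. Orthogonal projection to $\pi$, followed by $\mathcal A_\Sigma\otimes\lambda_p$, defines a nonzero functional $\lambda$ on forms of weight $(h,w)$ on $G_1$. It satisfies $\lambda\circ U=\alpha\lambda$. At each level it is integration against a cusp form $\mathcal A\in\pi^\vee$.

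**Definition 3.2.** Given $\varphi_\Sigma$ and a Schwartz function $\Phi_1$ on $F_\Sigma$, define $\Phi$ by
$$\widehat\Phi(B)=\widehat\Phi_1(t-xx^*)\,\varphi_\Sigma(x)\,\mathbf 1(T).$$
Let $\varphi$ be a locally constant function on $M_{2\times4}(\mathcal O_p)$ with $\varphi(dx)=\beta(\mathrm Nd)\varphi(x)$ for $d\in\mathrm{GL}_2(\mathcal O_p)$. Let $\mathsf f^\varphi$ be the combination of unipotent translates of $\mathsf f^0$ with $\mathcal W_B(\mathsf f^\varphi)=\varphi(x)\mathcal W_B(\mathsf f^0)$. Form $\mathbf E_3(\xi,\Phi)$ with $\mathsf f^\varphi$ in place of $\mathsf f^0$, and put
$$E(\varphi)=\lambda(\mathcal D\mathbf E_3).$$
Let $\varphi_N(x_1,x_2)=\beta(\mathrm Nx_1)$ if $x_1\in\mathrm{GL}_2(\mathcal O_p)$ and $x_2\in p^NM_2(\mathcal O_p)$, and $0$ otherwise. Put $E=E(\varphi_0)$.

**Proposition 3.3.** i) *For $u\in\mathrm{Sp}(\mathbb A_f^S)$,*
$$\langle c_{E(\varphi)}(1,m(u)),\mathbf v\rangle\doteq\lambda\big(\theta(\varphi_\Sigma\otimes\varphi\otimes\mathbf 1_u,\mathbf v)\cdot\mathbf E_1(\xi\kappa^{-2},\Phi_1)\big).$$

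ii) *For $k\in\mathrm{GL}_4(\mathcal O_p)$, we have $E(\varphi_N(\cdot\,k))\doteq[k\,\mathrm{diag}(p^N,1)]E$.*

iii) *Suppose $\varphi_\Sigma$ is cuspidal. For $g\in G_2(F_\Sigma)$,*
$$\partial E(g)=\mathcal L(\chi)\mathcal Z(\chi)\,y_g(\chi),$$
*where $y_g$ is a $\Lambda$-linear combination of fixed cusp forms. It vanishes unless $g\in Q\,J'm(a)n(b)$ with $b$ in a fixed lattice. Here $J'$ is the Weyl element of the second coordinate.*

iv) *$E$ is a Hecke eigenform of type $(\eta,\xi)$. Its Satake parameters are those of $\sigma\oplus\mathsf b\oplus\mathsf a\oplus\mathsf a^{-1}\oplus\mathsf b^{-1}$, and*
$$(U_1,U_2,U_3)=\big(\alpha,\ \xi_0(p)(1+q)\alpha,\ \xi_0(p)^2\alpha\big).$$

*Proof.* i) Before applying $\lambda$, both sides are forms on $G_1$. It suffices to compare their expansions at $m(d)$ with $d\in D^\times(\mathbb A_f^S)$. For $T=1$ we have $\mathrm{Pf}B=t-xx^*$. If $B$ is integral at $v$, it is equivalent to $(t-xx^*)\oplus1\oplus1$. The identity now follows place by place from (3.1), Lemma 3.1 and the definition of $\Phi$.

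ii) Suppose $a$ and $p^Na^{-1}$ are integral, and put $\varphi'(x)=\varphi(p^{-N}xa)$. Apply $[a]$ in the $G_2$ variable to $\mathsf f^\varphi$, and $[p^N]$ in the $G_1$ variable to $\mathsf f^{\varphi'}$. By (3.1), the resulting functions $\mathcal W_B$ are $\xi(\mathrm Na)$ and $\xi(p^{2N})$ times the same multiple of $\mathbf 1(t)\mathbf 1(T)\varphi(xa)$. Hence
$$[a]E(\varphi)=\xi(\mathrm Na/p^{2N})\,(q^{-2h-w}\alpha)^N\,E(\varphi').\tag{3.3}$$
This gives ii).

iii) The group $G_1(F)\times G_2(F)$ has two orbits on $P_3(F)\backslash G_3(F)$. The closed one contributes zero because $\mathcal A$ is cuspidal. The open one is represented by $\delta=Jn(X_0)$, with $X_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, in the copy of $G_2$ on the first two coordinates. Its stabilizer identifies the two copies of $G_1$ by the involution $\natural$ that exchanges $n(b)$ and $\bar n(b)$. Unfolding shows that $E$ is a Klingen Eisenstein series with
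$$\partial E(g)=\prod_{i=0}^{2}L^*_\Sigma(\nu\kappa^{-2i})\cdot\Big(\int_{G_1(\mathbb A)}\mathsf f(\delta(g_1,g))\,g_1\mathcal A\;dg_1\Big)\circ\natural .$$
The integral factors. The archimedean factor is independent of $\chi$. At $v\notin S$ it is the unramified doubling integral [LR], equal to
$$L_v(W\chi,0)\big/L_v(\nu,0)L_v(\nu\kappa^{-2},0).$$

*At $\Sigma$.* For $X=\left(\begin{smallmatrix}t'&y\\y^*&b\end{smallmatrix}\right)$, the value $\Phi(X)$ is a multiple of $\Phi_1(t')\cdot\Omega(Jn(t'))\varphi_\Sigma(\pm y)$, and $b$ is confined to a lattice. By cuspidality, $y$ has full rank on the support. This says that $\mathsf f_\Phi$ has compact support, modulo $P_3$, inside the open orbit. So the integral is a finite sum, polynomial in the values of $\chi^{\pm1}$ on uniformizers. The isotropic line defined by $g$ must lie in the Lagrangian $(1\ \ b)$, which gives the claim on the support.

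*At $p$.* By Lemma 3.1 ii), $\gamma(\nu)^{-1}\gamma(\nu\kappa^{-2})^{-1}\mathsf f^{\varphi_0}|_{G_2}$ is the normalized intertwiner of $\mathsf f_\Psi\in I_2(\xi^{-1}|\cdot|^3)$. Here $\Psi=\mathbf 1(t')\,\check\varphi(y)\,\mathbf 1(b)$, and $\check\varphi$ is the Fourier transform of $x_1\mapsto\varphi_0(x_1,0)$. By the local functional equation [LR], its doubling integral is $\doteq\gamma(W\chi)^{-1}$ times that of $\mathsf f_\Psi$.

Compute the latter in the coordinates $g_1=\bar n(b)m(y^{-1})n(t')$, in which Haar measure is $|\mathrm Ny|^{-1}db\,d^\times y\,dt'$. For $v\in\pi_p$, let $\bar v$ be the image in $\pi^+$ of $\int_{\mathcal O_p}\bar n(b)v\,db$. The integral is the functional that sends $v$ to the type $\eta$ component of
$$\int_{\mathrm{GL}_2(F_p)}\check\varphi(y)\,\xi^{-1}(\mathrm Ny)\,|\mathrm Ny|^{5/2}\,\pi^+(y)\bar v\;d^\times y .$$
This is a Godement–Jacquet integral for $\sigma^+\xi^{-1}\kappa^2=((W/W^+)\chi)^*(1)$. By its functional equation [GJ], it is $\doteq\gamma((W/W^+)\chi)$ times the type $\eta$ component of $\bar v$. So the factor at $p$ is $\doteq\gamma(W^+\chi)^{-1}$ times a fixed vector. Multiplying the local factors proves iii).

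iv) The Satake parameters are those of $I(\xi)$. The type and the eigenvalues of $U_1$ and $U_3$ follow from (3.3) and the identity $\sum_u\varphi_0(x_1,(x_1u+x_2)/p)=\varphi_0(x)$. Lemma 2.2 ii) gives $U_2$. ∎

## 4. Non-vanishing of a Fourier coefficient

For a tame level $K\subset G_1(F_\Sigma)$, let $\mathcal S^{\rm ord}(K)$ be the finite-dimensional space of ordinary cusp forms of weight $(h,w)$ and type $\eta$. The following is proved in the appendix.

**Proposition 4.1.** *Let $K$ be neat and $h'\in\{2,6\}$. Let $\xi'=\xi\chi_1\kappa^{-h'}$ for a fixed finite order character $\chi_1$ of $\Gamma$. Suppose that $\xi'^2\kappa^{-1}$ is ramified at $p$ when $\chi=\chi_0$. Let $\mathbf E=\mathbf E_1(\xi',\Phi_1)$ have level $K$, with $\Phi_1\ne0$.*

*For each cusp form $H$ of weight $(h',w)$, level $K$ and trivial type, $e_{\rm ord}(H\mathbf E^\flat)$ is interpolated by an element of $\Lambda\otimes\mathcal S^{\rm ord}(K)$. The values of these elements at $\chi_0$ span $\mathcal S^{\rm ord}(K)$.*

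Let $D^1$ be the norm one group. The next argument adapts Böcherer's solution of the basis problem.

**Lemma 4.2.** *A cusp form $H$ of weight $(2,w)$ that is orthogonal to all standard theta series is $D^1(\mathbb A)$-invariant.*

*Proof.* Consider the Eisenstein series on $G_2$ attached to $I_2(|\cdot|^{s+1})$. For sections coming from the Weil representation of $G_2\times\mathrm{Sp}$, it is holomorphic at $s=1$ and proportional to the theta integral over the anisotropic group $\mathrm{Sp}$. This is the Siegel–Weil formula [Ya].

Take data that are unramified outside $S$, and whose archimedean components are products of two of those used in §3.2. The restriction to $G_1\times G_1$ is an integral of products of standard theta series. It is therefore orthogonal to $H$ in the first variable.

Write $H=\sum H_i$ according to Hecke eigenvalues outside $S$. If $H_i$ is not $D^1(\mathbb A)$-invariant, its standard $L$-function is that of a pair of cusp forms of weights $w+4$ and $w+2$. This is finite and nonzero at $s=1$ by Shahidi's theorem. By the doubling identity, the product of the local doubling integrals at $S\cup\infty$ kills $\overline H_i$. We show that this forces $H_i=0$.

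At infinity the Schwartz function generates the same discrete series as $H_i$. So the integral is nonzero by Schur orthogonality.

At $v\in S$, let $\Phi$ be the indicator function of a small neighbourhood of $X_0$. Then the integral for $\mathsf f_\Phi$ acts on $\overline H_i$ by a nonzero scalar. Multiply $\widehat\Phi(B)$ by $\phi_v(B_{22})$, with $\phi_v\in C_c^\infty(F_v^\times)$. The resulting section comes from the Weil representation. Indeed, $x\mapsto xx^*$ is a submersion on matrices of rank at least $3$ in $M_4(F_v)$, and its image there contains every $B\neq0$.

This modification multiplies the Fourier coefficients of $\overline H_i\circ\natural$ by $\prod\phi_v(t)$. Since the $\phi_v$ are arbitrary, $H_i=0$. ∎

**Theorem 4.3.** *One can choose $\mathcal A_\Sigma$, $\Phi_1$, a cuspidal $\varphi_\Sigma$ and an integral matrix $a$ such that a coordinate of a standard coefficient of $[a]E$ is interpolated by some $C\in\Lambda[1/p]$ with $C(\chi_0)\ne0$.*

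*Proof.* For $v\in\Sigma$, let $C_v\subset\mathrm{SL}_2(F_v)$ be the principal congruence subgroup of large level $r$. Let $\psi_v$ be an additive character of conductor zero. For $v(b),v(c)\ge-2r$, the formula
$$\vartheta_{b,c}(j)=\psi_v(bj_{12}+cj_{21})$$
defines a character of $C_v$. Take $v(c)=-2r$ and $v(b)=1-2r$. We need three facts.

1. The section $\mathsf f_{\Phi_1}$, with $\Phi_1(t)=\psi_v(bt)$ for $v(t)\ge r$ and $0$ otherwise, transforms by $\vartheta_{b,0}$.
2. The character $\vartheta_{0,c}$ occurs in $\pi_v^\vee$. To see this, average a Whittaker function with value $1$ at the identity over the conjugate of $C_v$ with off-diagonal valuations $-r$ and $3r$. The average, taken against the Whittaker character, still has value $1$. This is Howe's construction. Conjugating back gives the vector $\mathcal A_v$.
3. The character $\vartheta_{b,c}$ is nontrivial on the intersection of $C_v$ with every maximal unipotent subgroup, since $v(bx^2-cy^2)\le1-2r$ for primitive $(x,y)$. So every Schwartz function transforming by $\vartheta_{b,c}^{-1}$ is cuspidal.

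Let $\mathbf E=\mathbf E_1(\xi\kappa^{-2},\Phi_1)$. Proposition 4.1 applies, because $\mathsf b^2\kappa^{-1}$ has nonzero weight at $\chi_0$. It gives $H$ of weight $(2,w)$ with $\lambda(H\mathbf E^\flat)$ nonzero at $\chi_0$.

Only the $\vartheta_{b,c}^{-1}$-component of $H$ contributes, and $D^1(\mathbb A)$-invariant forms contribute zero. By Lemma 4.2 we may therefore take $H$ to be a standard theta series, with $\varphi_\Sigma$ cuspidal and $\varphi_p$ left $\mathrm{GL}_2(\mathcal O_p)$-invariant.

Only the part of $\varphi_p$ supported on $xx^*\in\mathcal O_p^\times$ contributes. By Witt's theorem, this part is a finite sum of $\mathrm{Sp}(F_p)$-translates of functions supported on integral matrices. As $\mathrm{Sp}(F)$ is dense in $\mathrm{Sp}(F_p)$, we may assume that $\varphi_p$ itself has such support.

Let $H^\flat$ be the theta series with $\varphi_p$ replaced by $\beta(xx^*)\varphi_p(x)$. A high power of $U$ kills $H\mathbf E^\flat-\beta(-1)H^\flat\mathbf E$. So $\lambda(H^\flat\mathbf E)$ is nonzero at $\chi_0$.

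At $\chi_0$, the function $\beta(xx^*)\varphi_p(x)$ is continuous, $\beta$-equivariant, and supported on matrices of rank $2$ modulo $p$. It is therefore a uniform limit of linear combinations of the $\varphi_N(xk)$. The functional $\lambda=\lambda\circ e_{\rm ord}$ is continuous for the supremum norm on standard coefficients. Hence some $\varphi_N(xk)$ gives a nonzero value at $\chi_0$. Apply Proposition 3.3 i) and ii). ∎

## 5. Selmer groups and the Eisenstein ideal

Fix data as in Theorem 4.3. Let $\mathfrak p\subset\Lambda$ be the kernel of $\chi_0$. Put $M=\operatorname{ord}_{\chi_0}(\mathcal L\mathcal Z)$ and $R=\Lambda_{\mathfrak p}/\mathfrak p^M$. The function $\mathcal Z$ has no pole at $\chi_0$, since $\mathsf b$ has nonzero weight. We may assume $M>0$.

### 5.1. The congruence

**Proposition 5.1.** *There are a family $\mathbf G$ of weight $(h,w)$ and type $(\eta,\xi)$, and a unit $\mathcal U\in\Lambda_{\mathfrak p}$, such that*
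$$\mathbf G-\frac{\mathcal U}{\mathcal L\mathcal Z}\,E$$
*is cuspidal for every $\chi\in\mathfrak X$.*

*Proof.* Let $\Phi'$ be the indicator function of the lattice in Proposition 3.3 iii). Put $\xi'=\xi\chi_1\kappa^{-6}$. Choose $\chi_1$ so that Proposition 4.1 applies, and so that $L^*_\Sigma(\xi'^2\kappa^{-2})$ has order $0$ at $\chi_0$.

Take a small tame level $K_\Sigma$ fixing $E$ and $\mathbf E_2(\xi',\Phi')$. Choose representatives $g_j=J'm(a_j)n(b_j)$ for the finitely many $(Q,K_\Sigma)$-double cosets on which $y_g$ may be nonzero. Let $K_j$ be the projection of $Q\cap g_jK_\Sigma g_j^{-1}$ to $G_1$. By Lemma 2.2, $y_{g_j}\in\Lambda\otimes\mathcal S^{\rm ord}(K_j)$.

At $g_j$, the series $\mathbf E_1$ of (3.2) is, up to $\doteq$, attached to the nonzero Schwartz function
$$t\mapsto\Phi'\big(b_j+a_j^{-1}\mathrm{diag}(t,0)a_j^{*-1}\big).$$

Let $H$ have weight $(6,w)$, level $K_j$ and trivial type. Consider the section of $I(\chi_1^{-1}\kappa^6)$ of type $(1,\chi_1^{-1})$ that is supported on $Qg_jK_\Sigma K_p(r)$ at $S$ and has value $H$ at $g_j$. Let $\Theta$ be its Klingen Eisenstein series. Then
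$$e_{\rm ord}\big(\Theta\cdot\mathbf E_2^\flat(\xi',\Phi')\big)$$
is a family of the required weight and type. By Lemma 2.2 i), its constant term at $g_j$ is $L_\Sigma^*(\xi'^2\kappa^{-2})\,e_{\rm ord}(H\mathbf E_1^\flat)$. On the other double cosets it is zero.

By Proposition 4.1 and Nakayama's lemma, a $\Lambda$-linear combination $\mathbf G$ of such families satisfies $\partial\mathbf G(g)=\mathcal Uy_g$ on $G_2(F_\Sigma)$, for a unit $\mathcal U$. Lemma 2.2 ii) finishes the proof. ∎

Let $M_\chi$ be the module of forms with the weight, type and level of $\mathbf G_\chi$ whose standard coefficients lie in $\mathcal O[\chi]$. Consider the $\Lambda$-algebra generated by the spherical operators and the $U_i$. It maps to $\Lambda$ by the eigenvalues of $E$; call this map $\mathrm{eis}$.

The closure of its image in $\Lambda\times\prod\operatorname{End}M_\chi$ is a compact ring. Let $\widetilde{\mathbb T}$ be the local factor through which $\mathrm{eis}$ factors. Let $\mathbb T$ be the quotient of $\widetilde{\mathbb T}$ acting faithfully on cusp forms.

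**Corollary 5.2.** *The map $\mathrm{eis}$ induces a homomorphism $\mathbb T\to R$.*

*Proof.* The eigenvalues of $E$ differ from those of any cusp form, by the bound in the proof of Proposition 2.3. So $E$ lies in the space spanned by $M_\chi$.

Suppose $t\in\widetilde{\mathbb T}$ kills the cusp forms. Then $t\mathbf G=\mathrm{eis}(t)\,\mathcal U E/(\mathcal L\mathcal Z)$. By compactness of $\Lambda$, $t\mathbf G$ is a family. The coefficient in Theorem 4.3 shows that $\mathrm{eis}(t)\,\mathcal UC/(\mathcal L\mathcal Z)\in\Lambda[1/p]$. Hence $\operatorname{ord}_{\chi_0}\mathrm{eis}(t)\ge M$. ∎

### 5.2. Proof of Theorem 2.1

By Proposition 2.3, $\mathbb T$ is reduced and its classical points $\Pi$ are Zariski dense. The $\rho_\Pi$ glue to a determinant with trace $\mathbf t:G_{F,S}\to\mathbb T$. The ring $\mathbb T$ is generated by $\Lambda$, the $U_i$ and the image of a pseudodeformation ring, so it is Noetherian [Ch].

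Let $\mathcal B$ be the image of $\mathbb T[G_{F,S}]$ in $\prod\operatorname{End}\rho_\Pi$. It is finite over $\mathbb T$, because it embeds in a finite free module by $x\mapsto(\mathbf t(xg_i))_i$ for suitable $g_i$.

Localize and complete at the kernel of $\mathbb T\to R/\mathfrak p$, keeping the notation. By excellence $\mathbb T$ stays reduced. The five representations $\sigma,\mathsf b^{\pm1},\mathsf a^{\pm1}$ are absolutely irreducible and distinct at $\chi_0$. So the group ring surjects onto $M_4(R)\times R^4$. The trace form of the target is perfect, so this map factors through $\mathcal B$. Let $\mathcal K\subset\mathcal B$ be its kernel. Then $\mathbf t(\mathcal K)$ maps to zero in $R$, and $\mathcal K$ lies in the radical by Cayley–Hamilton.

**The cocycle.** Perturb the element $\tau_0$ of (Gen) by an element of inertia close to $1$. This gives $\tau\in G_{F_p}$ such that, at $\chi_0$, we have $\det\sigma^+(\tau)\ne-1$, and no two of
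$$\sigma^+,\quad\mathsf b,\quad\mathsf a,\quad\mathsf a^{-1},\quad\mathsf b^{-1},\quad\sigma/\sigma^+$$
share an eigenvalue of $\tau$.

By Proposition 2.3 ii) and Hensel's lemma, the characters $\det Y_2$, $Y_3/Y_2$ and $Y_4/Y_3$ take values in $\mathbb T$. They lift $\det\sigma^+$, $\mathsf b$ and $\mathsf a$. The trace of $\tau$ on $Y_2\oplus Y_2^\vee$ is $(1+\det Y_2(\tau)^{-1})\operatorname{tr}Y_2(\tau)$. Hence the characteristic polynomial $\mathsf P$ of $\tau$ on $Y_3$ has coefficients in $\mathbb T$. It lifts the characteristic polynomial on $\sigma^+\oplus\mathsf b$.

Let $e\in\mathcal B$ be the rank one projector, polynomial in $\tau$, for the eigenvalue on $Y_3/Y_2$. Put
$$\mathcal N=(1-e)\mathcal Be,\qquad\overline{\mathcal N}=\mathcal N/(1-e)\mathcal K\mathcal N=(\sigma\otimes N_\sigma)\oplus N_{\mathsf a}\oplus N_{\mathsf a^{-1}}\oplus N_{\mathsf b^{-1}},$$
where the $N$'s are finite $R$-modules. The elements $c(g)=(1-e)ge$ generate $\overline{\mathcal N}$ over $R$, and
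$$c(gg')=g\,c(g')+\mathsf b(g')c(g),\qquad c(\tau)=0.$$

For $g\in G_{F_p}$ we have $\mathsf P(\tau)ge=0$, since at classical points the image of $ge$ lies in $Y_3$. By the choice of $\tau$, it follows that $c(G_{F_p})\subset\sigma^+\otimes N_\sigma$.

For each constituent $\rho\ne\mathsf b$, the cocycle $c\,\mathsf b^{-1}$ gives a map
$$\operatorname{Hom}(N_\rho,R)\longrightarrow H^1(G_{F,S},\rho\,\mathsf b^{-1}\otimes R).$$
It is injective, because a coboundary that vanishes at $\tau$ is zero. Its image satisfies the Greenberg condition at $p$ when $\rho=\sigma$, and is locally trivial at $p$ otherwise. We bound the four modules.

- Since $\sigma\mathsf b^{-1}=W^*(1)\boldsymbol\chi^{-1}$, we get $\operatorname{length}N_\sigma\le\operatorname{ord}_{\chi_0}X_\Sigma(W)$.
- The character $\mathsf a^{-1}\mathsf b^{-1}$ is the Tate dual of $\nu\kappa^{-4}$. The main conjecture for totally real fields [Wi] and (1.1) give $\operatorname{length}N_{\mathsf a^{-1}}\le\operatorname{ord}_{\chi_0}\mathcal Z$.
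- We have $\mathsf a\mathsf b^{-1}=\kappa^{-1}$, whose local $H^1$ vanishes away from $p$. The everywhere locally trivial classes are dual to a subspace of $H^2(G_{F,S},\mathbb Q_p(2))=0$ [So]. So $N_{\mathsf a}=0$.
- Let $*$ be the anti-involution $g\mapsto g^{-1}$ of $\mathcal B$. Since each $\rho_\Pi$ is orthogonal, $*$ is the identity on $e^*\mathcal Be$. So $e^*c(g^{-1})=e^*c(g)$. The cocycle relation gives $e^*c(g^{-1})=-e^*c(g)$. So $N_{\mathsf b^{-1}}=0$.

It remains to show that $N_\sigma\oplus N_{\mathsf a^{-1}}$ has length at least $M$.

**The determinant.** Write this module as $\bigoplus_iR/z^{m_i}$, where $z$ generates $\mathfrak p$. Lift the generators to $y_i\in e_i\mathcal N$. Here $e_i$ is a rank one idempotent of $\mathcal B$, orthogonal to $e$, that lifts a primitive idempotent of the relevant factor. By Nakayama's lemma, the $y_i$ generate $\mathcal N$ over $(1-e)\mathcal B(1-e)$. Therefore
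$$z^{m_i}y_i=\sum_jk_{ij}y_j,\qquad k_{ij}\in e_i\mathcal Ke_j.$$

Let $V$ be the semisimple representation at a generic point of $\mathbb T$, and let $v$ span $eV$. If $\mathcal Nv=0$, then $g\mapsto\mathbf t(eg)$ is multiplicative on the corresponding component of the original Hecke algebra. At a classical point where $e$ is defined, this contradicts Proposition 2.3 i). So the vector $(y_jv)_j$ is nonzero.

Thus the endomorphism $\mathrm{diag}(z^{m_i})-(k_{ij})$ of $\bigoplus e_iV$ has determinant zero. Expand it by cycles. It equals $z^{\sum m_i}$ plus multiples of traces $\mathbf t(k_{i_1i_2}\cdots k_{i_si_1})$. This expression vanishes in the reduced ring $\mathbb T$, and the traces vanish in $R$. Hence $\sum m_i\ge M$, and
$$\operatorname{ord}_{\chi_0}\mathcal L+\operatorname{ord}_{\chi_0}\mathcal Z\le\operatorname{ord}_{\chi_0}X_\Sigma(W)+\operatorname{ord}_{\chi_0}\mathcal Z.\qquad∎$$

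## 6. Applications towards main conjectures

We return to the notation of §1.4.

### 6.1. Proof of Theorem A

**Approximation.** If $k_g\ge2$, put $g_n=g$. If $k_g=1$, take members $g_n\to g$ of a Hida family, of weight at least $2$ and level prime to $p$. Take members $f_n\to f$ of the Hida family of $f$ whose weights $k_n$ are constant modulo $p-1$, with $k_n-k_{g_n}$ even and at least $18$. We allow a power of $\omega$ in the nebentype of $f_n$, which makes the parity condition possible.

Define $W_n$ as $W$ was defined. By (Res), we may choose lattices so that $W_n\equiv W$ modulo $\varpi^n$, compatibly with the filtrations.

The similitude character of $W_n(\kappa\omega^{-1})^{k_n-1}$ is an even power of $\kappa$ times a fixed even Dirichlet character $\nu_0$, unramified outside $pN_fN_g$. By the choice of $F$, the character $\nu_0\circ\mathrm{Nm}$ is trivial on $-1$ at every place. So it equals $\xi_0^2$ for a finite order Hecke character $\xi_0$. Thus
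$$W_n(\kappa\omega^{-1})^{k_n-1}\big|_{G_F}=\sigma_n\otimes\xi_0\kappa^{h_n-1}$$
is as in §2.1, with $\pi_1$ and $\pi_2$ twists of the base changes of $f_n$ and $g_n$.

To arrange (Gen), fix $\tau_0\in\ker\kappa\cap\ker\xi_0$ lifting a nonzero power of Frobenius. Its eigenvalues on $\sigma_n^+$ are a fixed power of the $U_p$-eigenvalue of $f_n$, times numbers depending only on $g_n$. Forms of different weights have $U_p$-eigenvalues of different complex absolute values. So, once $g_n$ is chosen, (Gen) excludes only finitely many $f_n$.

Fix $\Sigma$ suitable for all $n$. Let $\mathcal L_n$ be $L_p(W_n)L_p(W_n')$ with the Euler factors at $\Sigma$ removed, and define $\mathcal L\ne0$ likewise. Then $\mathcal L_n\to\mathcal L$. By (1.2) and inductivity of gamma factors, Theorem 2.1 applies to $\mathcal L_n$, after the twist above.

**Passage to the limit.** Call $\chi_0$ *exceptional* if the similitude character of $W\chi_0$ has weight $2$, $3$ or $4$. For $W_n$, this is the condition excluded in Theorem 2.1. Suppose $\chi_0$ is not exceptional, and put $M=\operatorname{ord}_{\chi_0}\mathcal L$. For large $n$, $\mathcal L_n$ has $M$ zeros tending to $\chi_0$, none of them exceptional for $W_n$.

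Let $\widetilde X$ be the dual of $H^1$ of the mapping fibre of
$$R\Gamma(G_{F,S},\mathbf A)\to R\Gamma(F_p,\mathbf A/\mathbf A^+),$$
and define $\widetilde X_n$ likewise. These contain $X_\Sigma(W|_F)$ and $X_\Sigma(W_n|_F)$. By (Res) there are no global invariants, so $\widetilde X_n/\varpi^n\simeq\widetilde X/\varpi^n$.

Every element of the Fitting ideal of $\widetilde X$ is therefore a limit of elements of the Fitting ideals of the $\widetilde X_n$. By Theorem 2.1 these vanish, with multiplicity, at the $M$ zeros. Hence $\operatorname{ord}_{\chi_0}\widetilde X\ge M$.

The quotient $\widetilde X/X_\Sigma(W|_F)$ is finite. Otherwise $\rho_f^+\otimes\rho_g$ would have a crystalline Frobenius eigenvalue equal to a root of unity times $1$ or $p^{k_g-1}$. But its eigenvalues have absolute value $p^{(k_f+k_g-2)/2}$. Now (1.1) and Shapiro's lemma give
$$\operatorname{ord}_{\chi_0}L_p(W)L_p(W')\le\operatorname{ord}_{\chi_0}X(W)+\operatorname{ord}_{\chi_0}X(W').\tag{6.1}$$

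**Exceptional points.** Both sides of (6.1) are unchanged by $(W,\chi_0)\mapsto(W^*(1),\chi_0^{-1})$. For the left side this follows from (1.2) and the complex functional equation. For the right side it is duality for Selmer complexes [Ne, §8.9].

Up to a cyclotomic twist, $W^*(1)$ is attached to the conjugate forms, which satisfy the same hypotheses. The substitution sends the weights $2,3,4$ to $0,-1,-2$, which are not exceptional. So (6.1) holds for all $\chi_0$. ∎

### 6.2. Proofs of the remaining statements

*Theorem B.* The upper bounds give $\operatorname{ord}_{\chi_0}X(W)\le\operatorname{ord}_{\chi_0}L_p(W)<\infty$, and likewise for $W'$. By (6.1) both are equalities. ∎

*Corollary C.* The conditions on $k_g$ make $\bar\rho_g$ irreducible [BL, Remark 5.1.1]. Together with the hypotheses on $f$, this gives (Res). The representation $W'$ comes from a quadratic twist of $\psi$ satisfying the same hypotheses. So [BL, Theorem 5.1.2 and Appendix C] gives the upper bound for $W$ and $W'$. Their Selmer group is attached to the Tate dual, which is immaterial by the duality just used. Apply Theorem B. ∎

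*Corollary D.* The representation $\rho_f\otimes\rho_g(j)$ is pure of weight $-1$. So the Euler factor at $p$ in Hida's interpolation formula is nonzero, and the local terms in the control theorem vanish. Also the Greenberg and Bloch–Kato conditions agree. Evaluate Theorem B at $(\kappa\omega^{-1})^j$. ∎

## Appendix. A spanning criterion for Hilbert modular forms

We prove Proposition 4.1. Since $K$ is neat, a form on $G_1$ is a tuple of $V_1$-valued Hilbert modular forms. These are its expansions at finitely many $m(d)$, with $d\in D^\times(\mathbb A_f^S)$. Their levels are $\Delta\cap\Gamma_0(p^r)$, where $\Delta\subset\mathrm{SL}_2(F)$ has level prime to $p$. A power $U^a$ acts on each by $c(t)\mapsto c(p^{2a}t)$. So we may treat one $\Delta$ and one coordinate.

The projector $e_{\rm ord}$ extends to the completion of the cusp forms for the supremum norm. If all members of a family lie in a closed subspace, so do its Taylor coefficients, as one sees by applying bounded functionals. This gives the interpolation claim. It also shows that the value $\mathbf E^\flat_0$ of $\mathbf E^\flat$ at $\chi_0$ is a uniform limit of classical forms of fixed weight and nebentype.

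**Step 1: $\mathbf E_0^\flat\neq0$.** Consider totally positive $p$-adic units $t$, close to a fixed point of the support of $\widehat\Phi_1$, such that $t\,\mathrm Nd$ generates a prime $v$ outside $S$. All $v\notin S$ in a certain ray class of modulus prime to $p$ arise this way. By Lemma 3.1, the $t$-th coefficient is a nonzero multiple of $1+(\xi'^2\kappa^{-1})(\mathrm{Frob}_v)$. A character ramified at $p$ is not constant on such a ray class. So some coefficient is nonzero.

Rescale $\mathbf E^\flat_0$ so that it has a nonzero reduction $\overline E$.

Let $\mathcal R$ be the ring of functions on the first Igusa cover of the ordinary locus over $\overline{\mathbb F}_p$. We use the following facts [Kz, Hi3].

- $\mathcal R$ is a finitely generated domain, graded by weight. Its spectrum is smooth away from the cusps.
- Integral forms with nebentype at $p$ reduce into $\mathcal R$. Cusp forms reduce into the ideal $\mathcal R^0$ of the cusps.
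- An element of $\mathcal R^0$ of parallel weight $k$ lifts to a cusp form on $\Delta$ of some large weight $k'\equiv k \bmod 2(p-1)$.
- Under the Kodaira–Spencer trivialization of the canonical bundle, $U^a$ is an iterate of the relative Cartier operator, for suitable $a$.

The relative Frobenius $\mathrm{Fr}$ is a ring homomorphism with $U^a(\mathrm{Fr}(x)y)=x\,U^a(y)$.

**Step 2: lowering the weight.** Let $k=2h'+w$, and let $x\in\mathcal R^0$ have weight $k$. We claim that its $p$-depletion is the reduction of a cusp form $H$ of weight exactly $k$ on $\Delta\cap\Gamma_0(p^r)$, for some $r$.

Lift $x$ to weight $k'$. By Shimizu's theorem [Sz], the lift is a sum of theta series of $D$ with coefficients $\sum_{\mathrm Ny=t}\varphi(y)P(y)$, where $P$ is harmonic of parallel degree $k'-2$. By averaging, we may assume that $\varphi$ is fixed by the closure of $\Delta$. Depletion restricts the sum to a compact set on which $\mathrm Ny\in\mathcal O_p^\times$.

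On this set, $P(y)\,\mathrm{Nm}(\mathrm Ny)^{(k-k')/2}$ is homogeneous of degree $k-2$ under $\mathcal O_p^\times$. Harmonic polynomials of degree $k-2$ have no common zero there. So this function is a uniform limit of combinations of them, with locally constant $\mathcal O_p^\times$-invariant coefficients. Since $\mathrm{Nm}(t)^{(k-k')/2}\equiv1\bmod p$, a close approximation gives $H$.

As $\overline E$ is $p$-depleted, $U^a(x\overline E)=U^a(\overline H\,\overline E)$.

**Step 3: the Cartier operator.** The sum $\mathcal I=\sum_{j\ge1}U^{aj}(\mathcal R^0\overline E)$ is an ideal of $\mathcal R$. It has no zero away from the cusps. To see this, expand a nonzero element of $\mathcal R^0\overline E$ in local coordinates at a smooth point. Multiply by a monomial that moves one of its terms to exponent $p^{2aj}-1$ in every variable. Then $U^{aj}$ of the product is a unit at that point.

So $\mathcal I$ contains a power of $\mathcal R^0$. For $y\in\mathcal R^0$, it then contains $\mathrm{Fr}^j(y)$ for large $j$, and hence $y=U^{aj}\mathrm{Fr}^j(y)$. Thus $\mathcal I\supset\mathcal R^0$.

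Choose $a$ so that $U^a$ is also the identity on the reduction of $\mathcal S^{\rm ord}(K)$. Let $y$ lie in this reduction. Taking homogeneous parts and using Step 2, we can write $y=\sum_jU^{aj}(\overline H_j\overline E)$. Applying $e_{\rm ord}$ gives $y=\sum_je_{\rm ord}(\overline H_j\overline E)$. Nakayama's lemma completes the proof. ∎
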